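\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,tikz}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{The Fermi gerbe and the localisation of\\ topological boundary states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The boundary states of an insulator fill its bulk gap whenever an odd $K$-theory class is non-zero. We determine how much transport this class forces under ergodic boundary perturbations with rapidly decaying matrix elements. If $p$ is the lowest degree in its Chern character, the $q$-th moment of the position can be kept bounded exactly when $q<p-1$, and the infimum of its growth exponent is $\max\{0,\min\{q-p+1,q/p\}\}$. In every dimension, spectral flow and the Dixmier--Douady class of the Fermi gerbe are therefore the complete obstruction to a bounded mean square displacement. A single Weyl fermion in 3D can be given dense pure point spectrum and zero diffusion constant.
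\end{abstract}

\section*{Introduction}
When a crystalline insulator is cut along a hyperplane, the Bloch transform in the $n$ parallel directions turns its Hamiltonian into a family of self-adjoint Fredholm operators over $\TT^n$. If the class of this family in $K^1(\TT^n)$ is non-zero \cite{AS}, boundary states fill the bulk gap. The degree-one part of the class is spectral flow. Carey and Thiang \cite{CT} realised the degree-three part as the Dixmier--Douady (DD) class of a \emph{Fermi gerbe}, built from the boundary eigenspaces, and used it to protect the Fermi surface of the 5D Weyl semimetal. The same class protects the single Weyl fermion on the boundary of a 4D insulator.

Gap-filling is a proxy for the property of physical interest, which is that the boundary conducts even when it is disordered. This property is often taken to define a topological insulator \cite{SRFL}. It is fragile in several classes with chiral or particle-hole symmetry, but is regarded as robust in the class without symmetries \cite{Altland}, which is the one studied here. For $n=1$ this is a theorem: the edge has absolutely continuous spectrum throughout the gap \cite{ABJ,BW}, and even throughout a mobility gap \cite{BY}. For $n>1$, a non-zero strong invariant is known to exclude strong forms of localisation, such as the Aizenman--Molchanov bound, see \S6.6 of \cite{PSB} and \cite{BR}. These results do not decide the spectral type, or say how fast a boundary wave packet must spread.

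We will find the exact amount of spreading that topology forces. Let $p\in\{1,3,5,\ldots\}$ be the lowest degree in which the Chern character of the family is non-zero. Let $M_q(t)$ be the disorder-averaged $q$-th moment of the position along the boundary, for states with energy in the gap, and let $\beta_q$ be its growth exponent in $t$. Our main result, Theorem \ref{thm:main}, is that
\begin{equation}
\inf\beta_q=\begin{cases}0, & 0<q\leq p-1,\\ q-p+1, & p-1\leq q\leq p,\\ q/p, & q\geq p,\end{cases}\label{eqn:main}
\end{equation}
where the infimum is over all ergodic boundary perturbations with rapidly decaying matrix elements. Furthermore, $M_q$ can be made bounded exactly when $q<p-1$, and the spectrum can be made pure point exactly when $p>1$.

The mean square displacement, $q=2$, singles out the Fermi gerbe. With non-zero spectral flow, it is always ballistic. With zero spectral flow and a non-trivial gerbe, it is always unbounded, but may grow more slowly than any power of $t$. When both invariants vanish it can be made bounded, even if higher invariants keep the gap filled with spectrum.

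The main work is to construct the optimal perturbations. A unitary carrying an invariant of degree $p$ can be deformed into a copy of itself on a sublattice, plus a trivial part. This self-similarity is familiar from the entanglement renormalisation of Chern insulators \cite{Vidal,SM,CZG,Chan}. Iterating it removes the invariant to infinite scale, but the step at scale $R$ has range $R$. We implement each step by short-range \emph{delay lines}, timed so that every state follows a periodic orbit. The lines at scale $R$ have length at least $R$, and their number per unit volume is of order $R^{-p}$. All scales therefore fit into a finite boundary layer as soon as $p>1$. The resulting disorder is hierarchical; we make no claim that independent random potentials attain Eq.\ \eqref{eqn:main}.

\medskip

{\bf Notation}: We write $\langle x\rangle=1+|x|$, and $O(R^{-\infty})$ for a quantity which is $O(R^{-K})$ for every $K$. The position operators parallel to the boundary are $X_i$, and $\partial_iA=[X_i,A]$. The projections onto the sites $x=0$ and $|x|>R$ are $1_0$ and $1_{>R}$. Constants $C$ may change from line to line.

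\section{Warm-up: Boundary Hamiltonians, spectral flow and the Fermi gerbe}\label{sec:setup}
Let $\cH=\ell^2(\ZZ^n\times\cA)$, where $\cA$ is an infinite subset of some $\ZZ^l$. For a half-space, the label $a\in\cA$ records the depth and the orbital. Given an ergodic action of $\ZZ^n$ on a probability space $\Omega$, a bounded measurable family of operators $A=(A_\omega)$ is \emph{covariant} if translating $\omega$ conjugates $A_\omega$ by the corresponding lattice translation. We use two algebras of covariant operators,
\begin{align*}
\cM:\quad |A(x,a;x',a')|&\leq C_K(1+|x-x'|+|a-a'|)^{-K},\\
\cE:\quad |A(x,a;x',a')|&\leq C_K(1+|x-x'|+|a|+|a'|)^{-K},
\end{align*}
where the bounds hold for every $K$, uniformly in $\omega$. Thus $\cM$ comprises the local operators, and its ideal $\cE$ those which are concentrated at the boundary. The trace per unit boundary volume is $\cT(A)=\EE\sum_aA(0,a;0,a)$. Standard facts about these objects are collected in Appendix \ref{app:conventions}.

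A \emph{boundary Hamiltonian}, with bulk gap the open interval $\Delta$, is a non-random, translation-invariant, self-adjoint operator $H$ on $\cH$ such that:
\begin{itemize}
\item[(H1)] $\rho(H)\in\cM$ if $\rho'\in C_c^\infty(\Delta)$, and $\rho(H)\in\cE$ if $\rho\in C_c^\infty(\Delta)$;
\item[(H2)] $H\cE\subset\cE$, and $(H-\zeta)^{-1}\in\cM$ for non-real $\zeta$, with each seminorm bounded by a power of $|{\rm Im}\,\zeta|^{-1}$ on bounded sets of $\zeta$.
\end{itemize}
The basic example is the restriction to $\ZZ^n\times\ZZ_{\geq0}$ of a periodic finite-range Hamiltonian on $\ZZ^{n+1}$ with no spectrum in $\Delta$. There $H\in\cM$, and by Duhamel's formula a smooth function of $H$ agrees modulo $\cE$ with the restriction of the same function of the bulk Hamiltonian. The continuum Weyl Hamiltonians are also examples, see \S\ref{sec:Weyl}.

A \emph{boundary perturbation} of $H$ is an operator
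\begin{equation*}
H'=(H\oplus0)+V\quad{\rm on}\quad\cH\oplus\ell^2(\ZZ^n;\CC^N),\qquad V=V^*\in\cE,
\end{equation*}
for some ergodic $\Omega$ and some $N\geq0$. For a half-space, the $N$ extra orbitals per site may be absorbed by moving the boundary outwards by finitely many layers.

Choose a non-decreasing $g$ with $g'\in C_c^\infty(\Delta)$, $g(-\infty)=0$ and $g(\infty)=1$. The unitary
\begin{equation}
u=e^{2\pi i g(H)}\in1+\cE\label{eqn:u}
\end{equation}
has a smooth Bloch transform $u(k)$, which represents the $K^1(\TT^n)$ class of the family $H(k)$. This class is determined by its odd Chern numbers $\nu_J=\nu_J(u)\in\ZZ$, indexed by the subsets $J\subset\{1,\ldots,n\}$ of odd cardinality. We call
\begin{equation*}
p=\min\{|J|\,:\,\nu_J\neq0\}
\end{equation*}
the \emph{degree} of $H$, with $p=\infty$ for the zero class.

Recall from \cite{CT} that the Fermi gerbe uses the cover of $\TT^n$ by the sets $\{k:\lambda\notin\sigma(H(k))\}$, $\lambda\in\Delta$. To the overlap for $\lambda<\mu$, it assigns the determinant line of the eigenspaces with eigenvalue in $(\lambda,\mu)$.

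\begin{lemma}\label{lem:gerbe}
All spectral flows of the family $H(k)$ vanish if and only if $\nu_J=0$ for all $|J|=1$. The DD-class of its Fermi gerbe vanishes if and only if $\nu_J=0$ for all $|J|=3$.
\end{lemma}
\begin{proof}
Take $g$ strictly increasing wherever $0<g<1$. The eigenspaces of $H(k)$ at such energies are the eigenspaces of $u(k)$ with eigenvalue different from $1$. So spectral flow is the winding number of $\det u$, and the Fermi gerbe is the pullback under $u$ of the basic gerbe on the group of unitaries which are trace class perturbations of the identity. The DD-class of the latter is represented by $\pm\frac{1}{24\pi^2}{\rm tr}(u^{-1}du)^3$ \cite{MS}. Finally, $H^3(\TT^n,\ZZ)$ is torsion-free.
\end{proof}

The Chern numbers survive boundary perturbations, by a standard argument which we recall.

\begin{lemma}\label{lem:invariance}
Let $H'$ be a boundary perturbation of $H$. Then $\rho(H')\in\cE$ for $\rho\in C_c^\infty(\Delta)$. If $\theta$ is real, $\theta'\in C_c^\infty(\Delta)$, $\theta(-\infty)=0$ and $\theta(\infty)=m\in\ZZ$, then
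\begin{equation*}
\nu_J(e^{2\pi i\theta(H')})=m\,\nu_J.
\end{equation*}
In particular, if $p<\infty$, then $\Delta\subset\sigma(H')$ almost surely.
\end{lemma}
\begin{proof}
Let $R_s$ be the resolvent of $(H\oplus0)+sV$ at $\zeta$. Then
\begin{equation*}
R_s-R_0=-sR_0(1+sVR_0)^{-1}VR_0,\qquad(1+sVR_0)^{-1}=1-sVR_s.
\end{equation*}
By (H2) and Appendix \ref{app:conventions}, $R_s-R_0$ is continuous in $s$ with values in $\cE$, and its seminorms are bounded by powers of $|{\rm Im}\,\zeta|^{-1}$. The Helffer--Sj\"ostrand formula shows that $s\mapsto\rho((H\oplus0)+sV)$ is a continuous path in $\cE$. We may therefore deform $V$ to $0$, and then $\theta$ linearly to $mg$, arriving at $u^m$. For the last claim, the spectrum is almost surely constant, and a step function $\theta$ rising from $0$ to $1$ inside a spectral gap would give $e^{2\pi i\theta(H')}=1$.
\end{proof}

To measure transport, we put
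\begin{equation*}
\mathfrak{m}_q(A)=\sum_{x,a,a'}\langle x\rangle^q\,|A(x,a;0,a')|^2,\qquad q>0.
\end{equation*}
For a non-zero real energy cutoff $f\in C_c^\infty(\Delta)$, the moments and their growth exponents are
\begin{equation*}
M_q(t)=\EE\,\mathfrak{m}_q\big(e^{-itH'}f(H')\big),\qquad\beta_q=\limsup_{t\to\infty}\frac{\log M_q(t)}{\log t}.
\end{equation*}
By covariance, $M_q$ is even in $t$. If $\psi\in C_c^\infty(\Delta)$ is real and $\psi(\lambda)=\lambda$ on ${\rm supp}f$, we may replace $e^{-itH'}$ by $e^{-it\psi(H')}$, whose generator lies in $\cE$. This gives the \emph{ballistic bound}
\begin{equation}
M_q(t)\leq C_q\langle t\rangle^q.\label{eqn:ballistic}
\end{equation}

\section{Transport forced by the boundary invariants}\label{sec:lower}
We begin with a non-commutative form of the estimate of a mapping degree by a fractional Sobolev norm \cite{BBM}. Dyadic decompositions of this kind were brought into the theory of Chern numbers in \cite{SBS}. The norms $\|\cdot\|_q$ and the cyclic cocycles ${\rm Ch}_J$ are recalled in Appendix \ref{app:conventions}.

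\begin{lemma}\label{lem:dyadic}
Let $A\in\cE$, and let $v\in1+\cE$ be unitary. For even $q\geq2$,
\begin{equation*}
\|\partial_iA\|_q^q\leq C\|A\|^{q-2}\,\EE\,\mathfrak{m}_q(A),\qquad|\nu_J(v)|\leq C\,\EE\,\mathfrak{m}_{|J|}(v-1).
\end{equation*}
\end{lemma}
\begin{proof}
Multiply the kernel of $A$ by a smooth, even, dyadic partition of unity in $x-x'$, so that $A=\sum_{j\geq0}A^{(j)}$ with $\langle x-x'\rangle\asymp2^j$ on $A^{(j)}$. Both $A^{(j)}$ and $2^{-j}\partial_iA^{(j)}$ are integrals of $e^{ik\cdot X}Ae^{-ik\cdot X}$ against functions of bounded $L^1$ norm. Hence
\begin{equation*}
\|\partial_iA^{(j)}\|\leq C2^j\|A\|,\qquad\|\partial_iA^{(j)}\|_2\leq C2^j\|A^{(j)}\|_2.
\end{equation*}
Expand $\|\partial_iA\|_q^q=\pm\cT((\partial_iA^*\,\partial_iA)^{q/2})$ into dyadic pieces. The displacements in a trace add up to zero, so in a non-zero term the two largest indices $j\geq j'$ differ by at most a constant. Estimate these two factors in $\|\cdot\|_2$ and the others in operator norm. Summing over the other indices leaves
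\begin{equation*}
C\|A\|^{q-2}\sum_{|j-j'|\leq C}2^{jq}\|A^{(j)}\|_2\|A^{(j')}\|_2\leq C\|A\|^{q-2}\,\EE\,\mathfrak{m}_q(A).
\end{equation*}
For the second estimate, take $A=v-1$ and expand ${\rm Ch}_J(A^*,A,\ldots,A^*,A)$. By cyclicity, the piece with the largest index may be moved to the undifferentiated slot. There remain $|J|$ derivatives, and the same argument applies.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $H$ have degree $p<\infty$, and let $H'$ be any boundary perturbation.
\begin{itemize}
\item[(i)] $\beta_q\geq q-p+1$ for $q\leq p$, and $\beta_q\geq q/p$ for $q\geq p$.
\item[(ii)] If $p\geq3$, then $M_{p-1}$ is unbounded.
\item[(iii)] If $p=1$, there is no open subinterval of $\Delta$ in which $H'$ almost surely has pure point spectrum.
\end{itemize}
\end{proposition}
\begin{proof}
Fix $J$ with $|J|=p$ and $\nu_J\neq0$. Choose an interval $[\lambda_0,\lambda_1]$ and a real $h\in C_c^\infty(\Delta)$ such that $hf=1$ near this interval.

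(i) We first show that $\beta_p\geq1$. Take the continuous function which is constant outside $[\lambda_0,\lambda_1]$ and rises linearly from $0$ to $m$ inside it. Convolve it with an even mollifier at scale $1/m$ to obtain $\theta_m$, and put $\varphi_m=e^{2\pi i\theta_m}-1$. For large $m$,
\begin{equation*}
\varphi_m(\lambda)=\big(e^{2\pi im\frac{\lambda-\lambda_0}{\lambda_1-\lambda_0}}-1\big)\chi_m(\lambda)+\eta_0(m(\lambda-\lambda_0))+\eta_1(m(\lambda-\lambda_1)),
\end{equation*}
where $\chi_m$ is the mollified indicator of the interval, and $\eta_0,\eta_1\in C_c^\infty(\RR)$ are independent of $m$. The Fourier transform of $\chi_m$ is $O(\langle t\rangle^{-1}\langle t/m\rangle^{-\infty})$. Consequently $h\varphi_m(\lambda)=\int c_m(t)e^{-it\lambda}dt$, with
\begin{equation*}
\int\langle t\rangle^K|c_m(t)|\,dt\leq C_Km^K\log m,\qquad K\geq0.
\end{equation*}
Now $\varphi_m(H')=\int c_m(t)e^{-itH'}f(H')\,dt$. Lemmas \ref{lem:invariance} and \ref{lem:dyadic} and Minkowski's inequality give
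\begin{equation*}
m|\nu_J|\leq C\Big(\int|c_m(t)|\,M_p(t)^{1/2}dt\Big)^2\leq C_\epsilon m^{\beta_p+\epsilon},
\end{equation*}
so $\beta_p\geq1$. For $q\geq p$, H\"older's inequality gives $M_p\leq CM_q^{p/q}$. For $q\leq p$, use $M_p\leq R^{p-q}M_q+R^{p-K}M_K$ with $R=t^{1+\epsilon}$ and $K$ large. By Eq.\ \eqref{eqn:ballistic}, this yields $\beta_p\leq\beta_q+p-q$.

(ii) Put $q=p-1$, which is even, and suppose that $M_q$ is bounded. Write $W_t=e^{-it\psi(H')}$, $F=f(H')$ and $\partial=\partial_i$. By Lemma \ref{lem:dyadic}, the operators
\begin{equation*}
\gamma_t=FW_t^*\,\partial(W_t)F=FW_t^*\,\partial(W_tF)-F\,\partial F
\end{equation*}
are bounded in $L^q(\cT)$. They satisfy $\gamma_{t+s}=W_s^*\gamma_tW_s+\gamma_s$. Let $Y$ be a weak limit point in $L^q(\cT)$ of the means $\frac1T\int_0^T\gamma_t\,dt$ as $T\to\infty$. Then $Y=W_s^*YW_s+\gamma_s$, that is, $F\,\partial(W_s)F=[W_s,Y]$. Multiplying by $h(H')$ on both sides and using the Leibniz rule, we find $Y_1,Y_2\in L^q(\cT)$ such that
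\begin{equation*}
\partial\big(W_s\,(hf)^2(H')\big)=W_sY_1+Y_2W_s,\qquad s\in\RR.
\end{equation*}
Take $g$ with ${\rm supp}\,g'\subset[\lambda_0,\lambda_1]$, and let $v=e^{2\pi ig(H')}$. Integrating against the Fourier transform of $e^{2\pi img}-1$ gives
\begin{equation*}
\partial(v^m)=B_mY_1+Y_2B_m,\qquad B_m=e^{2\pi img(\psi(H'))}-1,\quad\|B_m\|\leq2.
\end{equation*}
Bounded elements are dense in $L^q(\cT)$. So for each $\delta>0$ we can write $\partial(v^m)=A'_m+A''_m$, with $\|A'_m\|+\|A'_m\|_q\leq C_\delta$ and $\|A''_m\|_q\leq\delta$. Since $\|\partial(v^m)\|\leq Cm$, we obtain $\|A''_m\|_p^p\leq(Cm+C_\delta)\delta^q$. Thus $\|\partial(v^m)\|_p^p=o(m)$, and H\"older's inequality gives the contradiction
\begin{equation*}
m|\nu_J|=|\nu_J(v^m)|\leq C\prod_{i\in J}\|\partial_i(v^m)\|_p=o(m).
\end{equation*}

(iii) This is the incompatibility of point spectrum with ballistic motion \cite{Simon}. Let $g'$ be supported in an interval of pure point spectrum, and let $v=e^{2\pi ig(H')}$. Almost surely, the operators $(v^m-1)1_0$ form a precompact set in the Hilbert--Schmidt norm. By dominated convergence, $e(R)=\EE\sup_m\|1_{>R}(v^m-1)1_0\|_{\rm HS}^2$ tends to zero. As $\EE\,\mathfrak{m}_2(v^m-1)\leq Cm^2$, Lemma \ref{lem:dyadic} and the Cauchy--Schwarz inequality give $m|\nu_J|\leq C\langle R\rangle+Cm\,e(R)^{1/2}$. Letting $m\to\infty$ and then $R\to\infty$ shows that $\nu_J=0$.
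\end{proof}

\section{Delay line construction}\label{sec:delay}
In this section we work on $\ZZ^r$, $r\geq2$, with finitely many orbitals per site. Fix a large integer $b$, and make one of the two choices
\begin{equation}
\ell=b\quad\mbox{(\emph{fast} lines)},\qquad\ell=b+(2\lfloor b/16\rfloor)^r\quad\mbox{(\emph{slow} lines)}.\label{eqn:choices}
\end{equation}
Define $z$ by $\ell=b^z$. Fast lines have $z=1$. Slow lines have $z<r$, with $z\to r$ as $b\to\infty$. Constants may depend on $b$.

Let $S$ be a translation-invariant unitary on $\ell^2(\ZZ^r;\CC^N)$, whose symbol $S:\TT^r\to{\rm SU}(N)$ is smooth and equal to $1$ for $|k|\geq1/b$. We will deform $S$ into a covariant unitary with a basis of periodic orbits.

\subsection{Coarse-graining}
Let $S_1$ be the copy of $S$ acting on $\ell^2(b\ZZ^r;\CC^N)$. Operators which are $b\ZZ^r$-periodic have symbols of size $b^rN$, with respect to the cell $\{0,\ldots,b-1\}^r$.

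\begin{lemma}\label{lem:similar}
The unitary $W=(S_1\oplus1)S^{-1}$ has a smooth, null-homotopic symbol $\TT^r\to{\rm SU}(b^rN)$.
\end{lemma}
\begin{proof}
Of the momenta which fold onto $k\in[-\pi,\pi]^r$, only $k/b$ can lie in the support of $S-1$. The folded symbol of $S$ is therefore
\begin{equation*}
1+\Pi(k)\otimes(S(k/b)-1),
\end{equation*}
where $\Pi(k)$ projects onto the vector $(e^{ik\cdot y/b})_{y\in\{0,\ldots,b-1\}^r}$. It equals $1$ for $|k|\geq1$. Deform $\Pi(k)$ to $\Pi(0)$, rotate this to the projection onto $y=0$, and dilate $S(k/b)$ to $S(k)$. The result is the symbol of $S_1\oplus1$.
\end{proof}

For $a\in\ZZ^r$, let $\Sigma_a={\rm diag}(e^{ia\cdot k},1,\ldots,1)$, which shifts the first orbital of each cell by $a$ cells. An \emph{elementary gate} is an operator $\Sigma_aC\Sigma_a^{-1}$ with $C$ a constant unitary matrix. The following is proved in Appendix \ref{app:circuits}.

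\begin{lemma}\label{lem:circuit}
For each $j\geq0$ there is a factorisation
\begin{equation}
W=e^{iB_j}\,(\Sigma_{a_{D_j}}C_{D_j}\Sigma_{a_{D_j}}^{-1})\cdots(\Sigma_{a_1}C_1\Sigma_{a_1}^{-1})\label{eqn:circuit}
\end{equation}
with $D_j=2^{o(j)}$ elementary gates, depending on $j$, such that $a_0=a_{D_j}=0$ and $|a_l-a_{l-1}|\leq1$. The symbol $B_j$ is Hermitian, and $\|B_j\|_{C^K}=O(b^{-Kj})$ for every $K$.
\end{lemma}

\subsection{Tracks}
The delay lines will run along subgraphs of $\ZZ^r$ indexed by binary words $w=w_0\ldots w_{j-1}$. Put $o(w)=\sum_iw_ib^i(e_1+e_2)$, and regard each $b^j\ZZ^r$ as a nearest-neighbour graph.

\begin{lemma}\label{lem:tracks}
For each word $w$ of length $j$ there is a $b^j\ZZ^r$-equivariant map $\iota_w$ from the graph $b^j\ZZ^r$ into $\ZZ^r$. It sends a vertex $x$ to $x+o(w)$, and edges to paths of length $\ell^j$, using no edge of $\ZZ^r$ twice. Moreover:
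\begin{itemize}
\item[(a)] The images of $\iota_w$ and $\iota_{w'}$ share no edge unless one word is a prefix of the other. In that case the longer word has the smaller image.
\item[(b)] For $i\leq j$, any $\ell^i$ consecutive steps along the image of a path produce a displacement $O(b^i)$.
\item[(c)] If $w,w'$ both have length $j$, one can go from $o(w)$ to $o(w')$ by at most $\ell^j$ steps along the $\iota_w$-image of the first axis, followed by at most $\ell^j$ steps along the $\iota_{w'}$-image of the second axis.
\end{itemize}
\end{lemma}
\begin{proof}
Consider one-letter words first. In the torus $(\ZZ/b)^r$, the $2r$ coordinate circles through $0$ and through $e_1+e_2$ are edge-disjoint. For fast lines, they define $\iota_0$ and $\iota_1$.

For slow lines, place a cube with $2\lfloor b/16\rfloor$ vertices per side next to the middle third of each circle. The cubes can be chosen disjoint from one another and from the circles, by putting them on opposite sides of each parallel pair. Each cube has a Hamiltonian cycle, which we may orient to have an edge parallel and adjacent to an edge of the circle. Exchange these two edges for the two rungs joining them. The circle now has length $\ell$, and it is still straight for two steps on either side of its base point.

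In general, $\iota_w$ is the composite of the rescaled maps $\iota_{w_i}$ from $b^{i+1}\ZZ^r$ into $b^i\ZZ^r$, for $i=j-1,\ldots,0$. If two words first differ in position $i$, their images use disjoint edges of $b^i\ZZ^r$, and the same maps are applied to both afterwards. This gives (a). The image of an edge of $b^i\ZZ^r$ has length $\ell^i$ and diameter $O(b^i)$, which gives (b). For (c), use the point
\begin{equation*}
o(w)+\sum_i(w_i'-w_i)b^ie_1=o(w')+\sum_i(w_i-w_i')b^ie_2.
\end{equation*}
By straightness near the base points and descending induction on $i$, it lies on the $\iota_w$-image of the first axis, at parameter $\sum_i(w_i'-w_i)\ell^i$. The same argument applies to $w'$ and the second axis.
\end{proof}

\subsection{A unitary with periodic orbits}
Let $\Omega=\varprojlim(\ZZ/b^j)^r$, with Haar measure. Translation by $\ZZ^r$ is ergodic, and each $\omega\in\Omega$ determines nested lattices $\Gamma_j=\omega+b^j\ZZ^r\subset\ZZ^r$.

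We say that a collection of contractions $A_j$ \emph{has range} $b^j$ if, for all $\epsilon,K>0$,
\begin{equation*}
\|A_j(x,y)\|\leq C_{\epsilon,K}|x-y|^{-K}\qquad{\rm whenever}\;|x-y|\geq b^{j(1+\epsilon)},
\end{equation*}
uniformly in $j$, $\omega$ and any other parameters. This estimate is preserved by adjoints, by products of boundedly many factors, and by sums of $b^{O(j)}$ terms.

\begin{proposition}\label{prop:unitary}
For some $N'$, there is a unitary $U\in\cM$ on $\ell^2(\ZZ^r;\CC^{N'})$ which is joined to $S\oplus1$ by a smooth path of unitaries in $\cM$. There are also covariant projections $P_j$ commuting with $U$, and increasing almost surely to $1$, such that:
\begin{itemize}
\item[(i)] the range of $P_j$ is spanned by rapidly decaying eigenvectors of $U$;
\item[(ii)] $\cT(1-P_j)\leq b^{j(z-r+o(1))}$;
\item[(iii)] the operators $\varphi(U)P_j$ for Borel $|\varphi|\leq1$, and $U^t$ for $|t|\leq b^{zj}$, have range $b^j$.
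\end{itemize}
\end{proposition}
\begin{proof}
\emph{Step 1: The dynamics.} Put $\cK_j=\ell^2(\Gamma_j;\CC^N)=\cK_{j+1}\oplus\cL_j$. Let $S_j$ and $W_j$ be the copies of $S$ and $W$ on $\cK_j$, with cells based at $\Gamma_{j+1}$. Then
\begin{equation}
W_jS_j=S_{j+1}\oplus1_{\cL_j}.\label{eqn:RG}
\end{equation}
We spread $W_j$ over $T_j=\ell^jD_j$ time steps, divided into $D_j$ \emph{stages} of duration $\ell^j$. Using the $j$-th factorisation in Lemma \ref{lem:circuit}, let $G_{j,t}$ be the $l$-th elementary gate when $t=l\ell^j$, and the identity otherwise. Include $e^{iB_j}$ in the last gate, so that $W_j=G_{j,T_j}\cdots G_{j,1}$.

Let $\cK$ be the direct sum of copies $\cK_j^{\pm,t}$ of $\cK_j$, for $j\geq0$ and $0\leq t\leq T_j$. We call these the \emph{layers} of level $j$. Define $U$ on $\cK$ by
\begin{equation*}
\cK_j^{-,t}\xrightarrow{\;1\;}\cK_j^{-,t-1},\qquad\cK_0^{-,0}\xrightarrow{\;S\;}\cK_0^{+,0},\qquad\cK_j^{+,t-1}\xrightarrow{G_{j,t}}\cK_j^{+,t},
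\end{equation*}
together with three identity maps at the top of each level:
\begin{align*}
\cK_j^{+,T_j}\supset\cK_{j+1}&\longrightarrow\cK_{j+1}^{+,0}&&\mbox{(going up),}\\
\cK_j^{+,T_j}\supset\cL_j&\longrightarrow\cL_j\subset\cK_j^{-,T_j}&&\mbox{(turning back),}\\
\cK_{j+1}^{-,0}&\longrightarrow\cK_{j+1}\subset\cK_j^{-,T_j}&&\mbox{(coming down).}
\end{align*}
This is unitary. Let $\Pi_j$ project onto $\cL_j\subset\cK_j^{-,T_j}$, and follow a vector $\xi$ in its range. It descends unchanged to $\cK_0^{-,0}$. By Eq.\ \eqref{eqn:RG}, it then enters $\cK_i^{+,0}$ as $S_i\xi$, for $i=0,\ldots,j$. It reaches $\cK_j^{+,T_j}$ as $\xi$, and turns back. Therefore
\begin{equation}
U^{\tau_j}\Pi_j=\Pi_j,\qquad\tau_j=2\sum_{i\leq j}(T_i+1)=b^{j(z+o(1))}.\label{eqn:period}
\end{equation}
The projections $U^s\Pi_jU^{-s}$, for $j\geq0$ and $0\leq s<\tau_j$, are mutually orthogonal. Indeed, for fixed $j$ they lie in different layers, and an orbit of level $j>i$ meets $\cK_i^{-,T_i}$ only inside $\cK_{i+1}$.

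\emph{Step 2: The layout.} We call the standard basis vectors of $\cK_j$ \emph{wires}. To each wire we assign a position in $\ZZ^r$ at each time $0\leq t\leq T_j$, to be used in both layers $\cK_j^{\pm,t}$.

First assign to stage $l$ of level $j$ a word $w_{j,l}$ of length $j$. Since $D_j=2^{o(j)}$, for large $j$ we can choose these $D_j$ words to be distinct and to begin with exactly $\lfloor j/3\rfloor$ zeros. For the finitely many remaining $j$, choose them arbitrarily. By Lemma \ref{lem:tracks}(a), each edge of $\ZZ^r$ belongs to boundedly many of the corresponding tracks. Let $w_{0,0}$ be empty, and let $w_{j,0}$ be $w_{j-1,D_{j-1}}$ followed by $0$. Translate all tracks by $\omega$, which makes sense because they are periodic.

Consider a wire belonging to $y\in\Gamma_j$, and put $x_0=y$. For $l\geq1$, let $x_l\in\Gamma_{j+1}$ be the base point of its cell. For the first wire of each cell, displace $x_l$ by $\pm b^{j+1}a_l$, with the sign chosen so that the $l$-th elementary gate only mixes wires with the same $x_l$. In stage $l$, the wire travels from $x_{l-1}+o(w_{j,l-1})$ to $x_l+o(w_{j,l})$. It changes track by Lemma \ref{lem:tracks}(c), and then follows the $\iota_{w_{j,l}}$-image of a path in $\Gamma_j$ from $x_{l-1}$ to $x_l$, of bounded non-zero length. We make the same choices in every cell. The journey has between $\ell^j$ and $C\ell^j$ edges, so it can be made in exactly $\ell^j$ time steps, with between $1$ and $C$ edges per step. The starting positions at level $j+1$ agree with the final positions at level $j$.

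In one stage, the wires use only two tracks, and traverse each of their edges boundedly many times. Summing over all stages and levels, each edge of $\ZZ^r$ is traversed boundedly many times. Hence each site receives at most $N'$ basis vectors of $\cK$, for some $N'$. Enumerate them covariantly, starting with those from $\cK_0^{-,0}$. This identifies $\cK$ with a coordinate subspace of $\ell^2(\ZZ^r;\CC^{N'})$, and we extend $U$ by the identity.

\emph{Step 3: Locality and homotopy class.} In one time step a wire moves a bounded distance, and elementary gates now act on-site. When $e^{iB_j}$ acts, the wires of each cell are at a common site. Its matrix elements between cells at distance $b^{j+1}|a|$, $a\neq0$, are $O((b^j|a|)^{-\infty})$ by Lemma \ref{lem:circuit}. Thus $U\in\cM$.

Write each $C_l=e^{iA_l}$ with $\|A_l\|\leq\pi$, and scale all $A_l$ and $B_j$ to zero. The same bounds show that this is a smooth path in $\cM$. Let $\mathsf{F}$ be the on-site involution exchanging $\cK_j^{+,t}$ with $\cK_j^{-,t}$. The path ends at $\mathsf{F}(S\oplus\mathsf{F}')$, where $S$ acts on $\cK_0^{-,0}$, and $\mathsf{F}'$ is a finite-range permutation of the other basis vectors which squares to $1$. Any self-adjoint unitary $\mathsf{F}\in\cM$ is joined to $1$ by $e^{i\pi s(1-\mathsf{F})/2}$. So $U$ is homotopic to $S\oplus1$.

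\emph{Step 4: Completeness of the orbits.} Define
\begin{equation*}
P_j=1_{\cK^\perp}+\sum_{i<j}\;\sum_{0\leq s<\tau_i}U^s\Pi_iU^{-s}.
\end{equation*}
Each layer of level $i$ has trace $Nb^{-ir}$, so summation by parts gives
\begin{equation*}
\sum_i\tau_i\,\cT(\Pi_i)=\sum_i\tau_iN(b^{-ir}-b^{-(i+1)r})=\sum_i2(T_i+1)Nb^{-ir}=\cT(1_\cK).
\end{equation*}
These sums converge because $z<r$. As $\cT$ is faithful, $P_j\uparrow1$ almost surely. The tail of the first sum gives (ii). Statement (i) follows from Eq.\ \eqref{eqn:period}, by taking the finite Fourier transform along the orbit of each basis vector of $\cL_i$.

\emph{Step 5: Ranges.} By a \emph{route} we mean a composite of consecutive arrows from Step 1. Consider a route which spends at most $\ell^j$ steps at levels $\geq j$, and visits each lower layer at most once. It meets at most $2\sum_{i<j}D_i+O(1)=b^{o(j)}$ stages. By Lemma \ref{lem:tracks}(b), each of these moves the wires by $O(b^j)$. It is followed by at most one gate, and the gates and $S$ lie in a bounded subset of $\cM$. By the Leibniz rule, $K$-fold commutators of the route with position operators are $O(b^{Kj(1+o(1))})$. Such routes therefore have range $b^j$.

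This applies to $U^s\Pi_i$ for $i<j$ and $0\leq s<\tau_i$. On $\cK$, the operator $\varphi(U)P_j$ is a combination of the $b^{O(j)}$ products $U^s\Pi_i(U^{s'}\Pi_i)^*$, with coefficients bounded by $1$. So it has range $b^j$.

Finally, let $U_{(j)}$ be $U$ with the turning-back maps at levels below $j$ replaced by zero. These maps act within the range of $P_j$, so
\begin{equation*}
U^t=U^tP_j+U_{(j)}^t(1-P_j),\qquad t\geq0.
\end{equation*}
Under $U_{(j)}$, a vector can only split at the top of a level $i\geq j$, and two such events are more than $\ell^j$ steps apart. For $t\leq\ell^j$, the restriction of $U_{(j)}^t$ to any layer is thus a sum of at most two routes of the above kind. This proves (iii), with negative $t$ handled by adjoints.
\end{proof}

\section{From unitaries to boundary Hamiltonians}\label{sec:lift}
We next show that any deformation of the unitary $u$ of Eq.\ \eqref{eqn:u} is realised, with its exact spectral data, by a boundary perturbation of $H$. Let $I$ be an open interval with compact closure in $\Delta$. After an affine change of energy scale, we may assume that $\overline{I}\subset(0,1)$ and $[0,1]\subset\Delta$.

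\begin{proposition}\label{prop:lift}
Let $U$ be joined to $u$ by a smooth path of unitaries in $1+\cE$. Write $U=e^{2\pi i\Lambda}$, using the branch with values in $[0,1)$. There are a boundary perturbation $H'$ of $H$, and an operator $L\in\cE$ from $\cH$ to the Hilbert space of $H'$, such that
\begin{equation}
\varphi(H')=L\,\varphi(\Lambda)\,L^*\label{eqn:lift}
\end{equation}
for all bounded Borel functions $\varphi$ vanishing outside $I$.
\end{proposition}
\begin{proof}
Choose $\delta>0$ with $\overline{I}\subset(4\delta,1-4\delta)$. We may take $g(\lambda)=\lambda$ on $[\delta,1-\delta]$, and we put $G=g(H)$.

\emph{Step 1: A Dirac operator on the circle.} Let $Q(s)$, $0\leq s\leq1$, be a smooth unitary path in $1+\cE$ from $1$ to $Uu^{-1}$, constant near its ends. Then $\Phi(s)=Q(s)e^{2\pi isG}$ extends smoothly to $\RR$ by $\Phi(s+1)=U\Phi(s)$. On $L^2(\RR/\ZZ;\cH)\cong\bigoplus_{m\in\ZZ}\cH$, consider
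\begin{equation*}
D=\frac{1}{2\pi i}\frac{d}{ds}+G=\bigoplus_m(m+G),\qquad D'=\Phi^{-1}\frac{1}{2\pi i}\frac{d}{ds}\Phi.
\end{equation*}
They differ by a bounded operator. Write $\wt{\cE}$ for the algebra $\cE$ with the enlarged label set $\ZZ\times\cA$. We claim that
\begin{equation}
\rho(D')-\rho(D)\in\wt{\cE}\qquad{\rm whenever}\;\rho'\in C_c^\infty(\RR).\label{eqn:smoothing}
\end{equation}
By Fourier inversion, this difference sends $\xi$ to the function
\begin{equation*}
s\mapsto\int_\RR\frac{\widehat{\rho'}(t)}{2\pi it}\Big(\Phi(s)^{-1}\Phi(s+t)-e^{2\pi itG}\Big)\xi(s+t)\,dt.
\end{equation*}
The bracket is smooth with values in $\cE$, periodic in $s$, and zero at $t=0$. Its derivatives grow polynomially in $t$. So the difference has a smooth $\cE$-valued integral kernel on the circle, whose Fourier coefficients decay rapidly. This proves Eq.\ \eqref{eqn:smoothing}.

Multiplication by $\Phi(s)^{-1}e^{2\pi is\Lambda}$ conjugates $\bigoplus_m(m+\Lambda)$ to $D'$, and only the summand $m=0$ has spectrum in $I$. Choose a real $\chi\in C_c^\infty(0,1)$ equal to $1$ on $I$. Then
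\begin{equation}
\varphi(D')=L_0\,\varphi(\Lambda)\,L_0^*,\qquad(L_0\xi)(s)=\Phi(s)^{-1}e^{2\pi is\Lambda}\chi(\Lambda)\xi.\label{eqn:lift0}
\end{equation}
Here $e^{2\pi is\Lambda}\chi(\Lambda)$ is a smooth function of $s$ and $U$ which vanishes at $U=1$. Thus $L_0$ is given by a smooth periodic $\cE$-valued function, and $L_0\in\wt{\cE}$.

\emph{Step 2: Discarding all but finitely many new orbitals.} Choose a smooth $\kappa$ with $\kappa(\lambda)=\lambda$ on $[3\delta,1-3\delta]$, $0\leq\kappa'\leq1$, and ${\rm supp}\,\kappa'\subset[2\delta,1-2\delta]$. Put $\kappa_\pm=\kappa(\pm\infty)$, and note that $\kappa(G)=\kappa(H)$. Let $\rho_+$ be a smooth step, equal to $0$ below $1-2\delta$ and to $1$ above $1-\delta$, and let $\rho_-(\lambda)=\rho_+(1-\lambda)$. Then $\kappa\rho_\pm=\kappa_\pm\rho_\pm$ and $\rho_+\rho_-=0$.

Let $E_\pm$ project onto the labels $(m,a)$ with $\pm m\geq1$ and $|m|+|a|>M$, and let $E=E_++E_-$. Since $0\leq G\leq1$, we have $\rho_\pm(D)E_\pm=E_\pm$. By Eq.\ \eqref{eqn:smoothing}, the operator
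\begin{equation*}
B=\rho_+(D')E_++\rho_-(D')E_-
\end{equation*}
differs from $E$ by an element of $\wt{\cE}$, whose norm is small for large $M$. Also, $B^*B$ commutes with $E_\pm$. So $B_1=B(B^*B+1-E)^{-1/2}$ is a partial isometry with
\begin{equation*}
B_1^*B_1=E,\qquad\kappa(D')B_1=B_1(\kappa_+E_++\kappa_-E_-).
\end{equation*}
Let $Z\in1+\wt{\cE}$ be the unitary part of the invertible operator $B_1+(1-B_1B_1^*)(1-E)$. Then $ZE=B_1$, and hence
\begin{equation*}
Z^*\kappa(D')Z=F\oplus(\kappa_+E_++\kappa_-E_-).
\end{equation*}
Here $F$ acts on the range of $1-E$, which is $\cH$ together with finitely many orbitals per site, and $F-(\kappa(H)\oplus0)\in\cE$. Since $\varphi\circ\kappa=\varphi$, Eq.\ \eqref{eqn:lift0} gives $\varphi(F)=L\varphi(\Lambda)L^*$ with $L=(1-E)Z^*L_0$.

\emph{Step 3: Restoring the bulk bands.} Let $h_+$ be a smooth step, equal to $0$ below $1-4\delta$ and to $1$ above $1-3\delta$, and let $h_-(\lambda)=h_+(1-\lambda)$. The functions $r_\pm=\pm(\lambda-\kappa)h_\pm$ are non-negative, with $r_+-r_-=\lambda-\kappa$ and $h_\pm r_\pm=r_\pm$. Extend $r_\pm(H)$ by zero to the new orbitals, and set
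\begin{equation*}
H'=F+h_+(F)\,r_+(H)\,h_+(F)-h_-(F)\,r_-(H)\,h_-(F).
\end{equation*}
We have $h_\pm(F)-(h_\pm(H)\oplus0)\in\cE$, and $r_\pm(H)\cE\subset\cE$ by (H1) and (H2). Thus $h_\pm(F)r_\pm(H)h_\pm(F)$ differs from $r_\pm(H)$ by an element of $\cE$, and $H'$ is a boundary perturbation of $H$.

The two sandwiched operators are self-adjoint and non-negative. They are supported on the spectral subspaces $F\geq1-4\delta$ and $F\leq4\delta$ respectively. These subspaces therefore reduce $H'$, with $H'\geq1-4\delta$ on the first and $H'\leq4\delta$ on the second. On their common complement, $H'=F$. Hence $\varphi(H')=\varphi(F)$.
\end{proof}

\begin{remark}\label{rem:gap}
If $p=\infty$ we may take $U=1$, and then $H'$ has no spectrum in $I$. This recovers the known fact that the $K$-theory class is the only obstruction to opening a gap, cf.\ \cite{MP}.
\end{remark}

\section{Minimal transport and the role of the Fermi gerbe}\label{sec:main}

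\begin{theorem}\label{thm:main}
Let $H$ be a boundary Hamiltonian of degree $p<\infty$. Let $I$ be an open interval with compact closure in $\Delta$, let $f\in C_c^\infty(I)$ be real and non-zero, and let $q>0$.
\begin{itemize}
\item[(a)] Some boundary perturbation has $\sup_tM_q(t)<\infty$ if and only if $q<p-1$.
\item[(b)] The infimum of $\beta_q$ over all boundary perturbations is
\begin{equation*}
\max\big\{0,\,\min\{q-p+1,\,q/p\}\big\}.
\end{equation*}
\item[(c)] Some boundary perturbation almost surely has pure point spectrum in $I$ if and only if $p>1$.
\end{itemize}
If $p\geq3$, a single $H'$, independent of $f$ and $q$, attains the infimum in (b) for all $q\leq p$. Almost surely its spectrum in $I$ is dense pure point, with a basis of rapidly decaying eigenfunctions. It also satisfies
\begin{equation}
\EE\,\sup_t\,\mathfrak{m}_q\big(e^{-itH'}1_I(H')\big)<\infty,\qquad q<p-1.\label{eqn:DL}
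\end{equation}
\end{theorem}
\begin{proof}
Prop.\ \ref{prop:lower} gives the lower bound in (b) and the ``only if'' parts of (a) and (c). For $p=1$, Eq.\ \eqref{eqn:ballistic} completes the proof. So let $p\geq3$.

Truncating $u-1$ to finitely many labels and taking the unitary part deforms $u$ into a smooth map $\TT^n\to{\rm U}(N)$. The group $K^1(\TT^n)$ is freely generated by the pullbacks of the Bott classes under $\TT^n\to\TT^J\to S^{|J|}$, and the coefficients of $u$ in this basis are the $\pm\nu_J$. Since there are infinitely many labels available, $u$ is smoothly homotopic in $1+\cE$ to
\begin{equation*}
1\oplus\bigoplus_{J:\,\nu_J\neq0}S_J.
\end{equation*}
Here $S_J$ depends only on the momenta in $J$. As $|J|\geq3$, it can be taken special unitary, and equal to $1$ outside the ball of radius $1/b$ in $\TT^J$.

Apply Prop.\ \ref{prop:unitary} to each $S_J$, with $r=|J|$, acting identically on all parallel copies of $\ZZ^J$ in $\ZZ^n$. We obtain a unitary $U=1\oplus\bigoplus_JU_J\in1+\cE$ which is homotopic to $u$ and covariant over $\varprojlim(\ZZ/b^j)^n$. Let $H'$ and $L$ be given by Prop.\ \ref{prop:lift}. By Eq.\ \eqref{eqn:lift}, the spectrum of $H'$ in $I$ is almost surely pure point. Its eigenspaces are spanned by the images under $L$ of rapidly decaying eigenvectors of $U$, and these images decay rapidly. The eigenvalues are dense in $I$ by Lemma \ref{lem:invariance}.

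For the moments, Eq.\ \eqref{eqn:lift} allows us to treat one summand $U_J$ at a time, and we drop the index $J$. Let $|\varphi|\leq1$. Given $R$, choose $j$ with $b^j\asymp R^{1-\epsilon}$. By Prop.\ \ref{prop:unitary}(iii) and the rapid decay of $L$,
\begin{equation*}
\|1_{>R}L\varphi(\Lambda)L^*1_0\|_{\rm HS}\leq O(R^{-\infty})+\|L\|\,\|(1-P_j)L^*1_0\|_{\rm HS}.
\end{equation*}
The last norm is independent of $\varphi$, and its mean square is $\cT(L(1-P_j)L^*)\leq\|L\|^2\,\cT(1-P_j)$. So Prop.\ \ref{prop:unitary}(ii) gives, for every $\epsilon>0$,
\begin{equation}
\EE\,\sup_{|\varphi|\leq1}\|1_{>R}L\varphi(\Lambda)L^*1_0\|^2_{\rm HS}\leq C_\epsilon R^{z-r+\epsilon}.\label{eqn:tail}
\end{equation}
With fast lines, $z=1$. Summing Eq.\ \eqref{eqn:tail} over dyadic $R$, with weight $R^q$, proves Eq.\ \eqref{eqn:DL} and the ``if'' part of (a).

Now take $\varphi(\lambda)=e^{-it\lambda}f(\lambda)$. Then $\varphi(\Lambda)=\sum_mc_mU^m$ with $c_m=O(\langle t+2\pi m\rangle^{-\infty})$. By Prop.\ \ref{prop:unitary}(iii), the left side of Eq.\ \eqref{eqn:tail}, for this $\varphi$ alone, is $O(R^{-\infty})$ once $R\geq\langle t\rangle^{1/z+\epsilon}$. Using Eq.\ \eqref{eqn:tail} for the smaller dyadic $R$, we see that the summand contributes an exponent of at most
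\begin{equation*}
\max\Big\{0,\,1+\frac{q-r}{z}\Big\}.
\end{equation*}
Recall that $r\geq p$. For fast lines, this is at most $\max\{0,q-p+1\}$. For slow lines, it tends to $q/r\leq q/p$ as $b\to\infty$. This proves (b).
\end{proof}

\begin{figure}[h]
\begin{center}
\begin{tikzpicture}[xscale=1.1,yscale=0.9]
\draw[->] (0,0) -- (7.2,0) node[right] {$q$};
\draw[->] (0,0) -- (0,3) node[above] {$\inf\beta_q$};
\foreach \x in {1,...,6} \draw (\x,0.06) -- (\x,-0.06) node[below] {$\x$};
\foreach \y in {1,2} \draw (0.05,\y) -- (-0.05,\y) node[left] {$\y$};
\draw[dashed] (0,0) -- (2.7,2.7) node[right] {$p=1$};
\draw[very thick] (0,0) -- (2,0) -- (3,1) -- (6.9,2.3) node[right] {$p=3$};
\draw[dashed] (4,0) -- (5,1) -- (6.9,1.38) node[right] {$p=5$};
\end{tikzpicture}
\end{center}
\caption{The least growth exponent of the $q$-th moment allowed by an invariant of degree $p$. For the Fermi gerbe (thick line), the mean square displacement lies exactly at the threshold.}\label{fig:exponents}
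\end{figure}

The case $q=2$ gives the Fermi gerbe a dynamical meaning, see Fig.\ \ref{fig:exponents}.

\begin{corollary}\label{cor:gerbe}
For a boundary Hamiltonian in any dimension, with $I$ and $f$ as above, the following are equivalent:
\begin{itemize}
\item[(i)] some boundary perturbation has bounded mean square displacement $M_2(t)$;
\item[(ii)] all spectral flows vanish, and the Fermi gerbe has zero DD-class.
\end{itemize}
\end{corollary}
\begin{proof}
By Theorem \ref{thm:main}(a) and Remark \ref{rem:gap}, (i) holds exactly when $p>3$. By Lemma \ref{lem:gerbe}, so does (ii).
\end{proof}

\subsection{Weyl Hamiltonians in 3D and 5D}\label{sec:Weyl}
For odd $n$, the Weyl Hamiltonian is $H^{\rm W}=-i\gamma\cdot\nabla$ on $\RR^n$, where the $\gamma_i$ generate an irreducible Clifford representation. It models the boundary of an $(n+1)$-dimensional insulator, and the bulk of an $n$-dimensional semimetal near one Weyl point. Call an operator \emph{smoothing} if its integral kernel and all derivatives of the kernel are $O(\langle x-y\rangle^{-\infty})$.

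\begin{corollary}\label{cor:Weyl}
Let $I$ be a bounded open interval. Consider the perturbations of $H^{\rm W}$ by $\ZZ^n$-ergodic smoothing operators, which may also couple to finitely many impurity orbitals per unit cell.

For $n=3$, every such perturbation has unbounded mean square displacement. One of them has dense pure point spectrum in $I$, and $M_2(t)=O(t^\epsilon)$ for all $\epsilon>0$ and $f\in C_c^\infty(I)$. In particular, its diffusion constant $\lim_{t\to\infty}M_2(t)/t$ vanishes.

For $n=5$, one of them has dense pure point spectrum in $I$, and bounded mean square displacement for all $f\in C_c^\infty(I)$.
\end{corollary}
\begin{proof}
For a suitable bell function $w\in C_c^\infty(\RR)$, the functions $\sqrt2\,w(s-x)\sin(\pi(a+\frac12)(s-x))$, with $x\in\ZZ$ and $a\in\ZZ_{\geq0}$, form an orthonormal basis of $L^2(\RR)$ \cite{CM}. Their tensor products identify spinors on $\RR^n$ with a space $\ell^2(\ZZ^n\times\cA)$, and smoothing operators with $\cE$. The Fourier transform of a basis function is a sum of Schwartz bumps centred at momenta $\pm\pi(a_i+\frac12)$. So a Fourier multiplier whose derivatives of all orders are bounded lies in $\cM$, and a compactly supported one lies in $\cE$. Differentiation preserves smoothing operators. Thus (H1) and (H2) hold with $\Delta=\RR$.

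Take $g-\frac12$ odd, with ${\rm supp}\,g'\subset(-1,1)$. The symbol $e^{2\pi ig(\gamma\cdot\xi)}$ of $u$ equals $1$ outside the unit ball, and it is the Bott generator on the ball modulo its boundary. The degree is therefore $p=n$, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{remark}[Scope of the result]
The lower bounds hold for every boundary perturbation, including independent random potentials in a boundary layer. The optimal perturbations are special. They are not small, and their matrix elements decay faster than any power without being of finite range. We have not shown that the infimum is attained for $q>p$, or that it is unchanged within the class of finite-range perturbations. We have also not treated the surface of a semimetal, where disorder couples boundary states to a gapless bulk. Theorem \ref{thm:main} does show that diffusion of a disordered Weyl fermion cannot be deduced from topology, rapid decay and ergodicity alone.
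\end{remark}

\appendix
\section{Operator conventions}\label{app:conventions}
A covariant operator lies in $\cM$ exactly when all its iterated commutators with the coordinate operators of $\ZZ^n\times\cA$ are bounded, uniformly in $\omega$. By the Leibniz rule, $\cM$ is a Fr\'echet $*$-algebra. It is closed under inversion, and each seminorm of $A^{-1}$ is bounded by a polynomial in $\|A^{-1}\|$ and the seminorms of $A$. For unitary $U\in\cM$ and self-adjoint $A\in\cM$, the $K$-fold commutators of $U^t$ and $e^{itA}$ are $O(\langle t\rangle^K)$. Fourier inversion then shows that $\cM$ is closed under smooth functional calculus. Since $\cE$ is an ideal, Duhamel's formula gives $\rho(A)-\rho(A')\in\cE$ whenever $A-A'\in\cE$. In particular, the unitary part of an invertible element of $1+\cE$ lies in $1+\cE$.

The functional $\cT$ is a faithful, normal, semifinite trace on the von Neumann algebra of covariant operators. The spaces $L^q(\cT)$, with norms $\|A\|_q=\cT(|A|^q)^{1/q}$, contain $\cE$. They satisfy H\"older's inequality and are reflexive for $1<q<\infty$ \cite{FK}. By covariance, $\|A\|_2^2=\EE\|A1_0\|_{\rm HS}^2$.

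For $J$ of odd cardinality $r$, summing over the orderings $\pi$ of $J$ defines a cyclic cocycle on $\cE$,
\begin{equation*}
{\rm Ch}_J(A_0,\ldots,A_r)=\sum_\pi{\rm sgn}(\pi)\,\cT(A_0\,\partial_{\pi_1}A_1\cdots\partial_{\pi_r}A_r).
\end{equation*}
The odd Chern numbers of a unitary $v\in1+\cE$ are
\begin{align*}
\nu_J(v)&=c_r\sum_\pi{\rm sgn}(\pi)\,\cT(v^*\partial_{\pi_1}v\cdots v^*\partial_{\pi_r}v)\\
&=\pm c_r\,{\rm Ch}_J(v^*-1,v-1,\ldots,v^*-1,v-1).
\end{align*}
They are homotopy invariant and additive under products. The constant $c_r$ is chosen so that, for translation-invariant $v$, one obtains the integer winding number of $v(k)$ over the coordinate subtorus $\TT^J$. See \cite{PSB} for details.

\section{Approximation by elementary gates}\label{app:circuits}
We prove Lemma \ref{lem:circuit} by a splitting method, as was done for loops in \cite{OS}. We need Suzuki's product formulae \cite{Suzuki}, with the error bound in \cite{Childs}. For every $K$ there is a constant $C_K$ with the following property. Given Hermitian matrices $h_1,\ldots,h_m$, a product of at most $C_Km$ factors $e^{itch_l}$, with real coefficients $c$ independent of $t$ and of the matrices, approximates $e^{it\sum h_l}$ to within $C_K(|t|\sum\|h_l\|)^{K+1}$.

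Subdividing a smooth null-homotopy writes $W$ as a finite product of factors $e^{iA}$, with $A(k)$ smooth, Hermitian and traceless. Truncating the Fourier series of $A$ at $|a|\leq R$ causes an error $O(R^{-\infty})$. The traceless matrices have a basis of rank-one nilpotents. So the truncated series is a sum of $O(R^r)$ terms
\begin{equation*}
h(k)=Ye^{ia\cdot k}+Y^*e^{-ia\cdot k},
\end{equation*}
with $Y$ a rank-one nilpotent, and the sum of their norms is bounded independently of $R$. After a constant unitary conjugation, $Y$ is a multiple of the matrix unit $E_{12}$, and then $e^{ith}=\Sigma_ae^{it(Y+Y^*)}\Sigma_a^{-1}$. Thus each $e^{ith}$ is a product of three elementary gates.

Apply the product formula $R$ times with $t=1/R$. Insert gates with $C=1$, so that the shifts $a_l$ form a closed path with steps of length at most one. This approximates $W$ uniformly to within $C_KR^{-K}$, using at most $C_KR^{r+2}$ gates. Now take $R=\lceil2^{\eta j}\rceil$, and let $\eta\to0$ and $\eta K\to\infty$ sufficiently slowly as $j\to\infty$. We obtain products $W^{(j)}$ of $D_j=2^{o(j)}$ gates, with $\|W-W^{(j)}\|_{C^0}=O(b^{-Kj})$ for every $K$.

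Each $W^{(j)}$ is a unitary trigonometric polynomial of degree at most $D_j$, so its derivatives of any fixed order are $2^{o(j)}$. The interpolation inequality $\|\cdot\|_{C^m}^2\leq C_m\|\cdot\|_{C^0}\|\cdot\|_{C^{2m}}$ then extends the error bound to every $C^m$ norm. For large $j$, define $B_j$ by $e^{iB_j}=W(W^{(j)})^{-1}$, using the principal logarithm. For the finitely many smaller $j$, reuse any one of these factorisations. \qed

\end{document}
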